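\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}\newcommand{\cQ}{\mathcal Q}\newcommand{\cW}{\mathcal W}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\PP}{\mathbb P}
\newcommand{\fl}[1]{\lfloor #1\rfloor}\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Diff}{Diff}\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\ord}{ord}

\title{Unobstructed Graded Deformations and Liftings of Klt Threefold Singularities to Characteristic Zero}
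\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
{\let\thefootnote\relax
\footnotetext{2020 \textit{Mathematics Subject Classification}. Primary 14B07; Secondary 14E30, 14G17.}
\footnotetext{\textit{Key words and phrases}. klt singularities, Witt vectors, plt blow-ups, unobstructed deformations.}}

\begin{abstract}
We regard a plt blow-up of a threefold singularity as a deformation of a graded local complete intersection over the exceptional surface, and show that the obstructions to such deformations vanish in characteristic $p>5$. We deduce that every three-dimensional klt singularity over an algebraically closed field $k$ of characteristic $p>5$ lifts to the ring $W(k)$ of Witt vectors. The singularity need not be isolated, $\Q$-Gorenstein or $F$-pure. For $p=2,3,5$ we give three-dimensional klt singularities which do not lift modulo $p^2$. Thus all klt threefold singularities over $k$ lift to $W(k)$ if and only if $p>5$.
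\end{abstract}

\tableofcontents

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$. We write $W=W(k)$ for its ring of Witt vectors and $W_m=W/p^m$. Since the work of Deligne and Illusie \cite{DI}, liftability has been one of the main links between geometry over $k$ and complex geometry. Frobenius split schemes lift to $W_2$ (see \cite{Zda}). It is conjectured that normal projective Frobenius split varieties lift to $W$ \cite{AZ,BBKW}, and Bernasconi, Brivio, Kawakami and Witaszek proved this for surfaces \cite{BBKW}. Here we study the lifting problem for the singularities of the minimal model program.

By a \emph{klt singularity} we mean the complete local ring $R=\widehat\cO_{X,x}$ at a closed point of a normal variety $X$ over $k$, where $(X,\Delta)$ is klt for some effective $\Q$-divisor $\Delta$. A \emph{lifting of $R$ to $W$} is a complete Noetherian local flat $W$-algebra $\wt R$ with $\wt R/p\cong R$. A lifting to $W_2$ is any flat $W_2$-algebra with reduction $R$. In dimension two liftings exist, because deformations of a resolution are unobstructed and can be blown down. Our subject is the next case:
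\begin{center}
Does every three-dimensional klt singularity lift to $W$?
\end{center}
The closest earlier result is due to Kawakami, Takamatsu, Tanaka, Witaszek, Yobuko and Yoshikawa \cite{QF1,QF2}. They proved that $\Q$-factorial klt threefold singularities are quasi-$F$-split for $p>42$, and therefore lift to $W_2$. They also showed that this bound is optimal for quasi-$F$-splitting. To our knowledge no general result was known modulo $p^3$, for any $p$. We obtain the following.

\medskip\noindent
\textbf{Theorem \ref{th:main}.} \emph{Let $p>5$. Every three-dimensional klt singularity $R=\widehat\cO_{X,x}$ has a lifting $\wt R$ to $W$. If $rK_X$ is Cartier at $x$ for some $r>0$, then $\wt R$ can be chosen so that $rK_{\wt R}$ is Cartier.}
\medskip

This applies to all terminal, canonical and strongly $F$-regular threefold singularities in characteristic $p>5$. The statement is local, and we do not address the conjecture on projective varieties.

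The proof starts from a plt blow-up $Y\to X$ with exceptional surface $S$. We do not try to lift a log resolution. Instead we pass to a space with a torus action over $Y$, on which both $S$ and $K_Y$ become principal. The divisor $V$ lying over $S$ is then a local complete intersection with a volume form. Duality turns the obstructions to deforming $V$ into K\"ahler differentials of negative degree. The residues of such a differential are regular, however singular the polar curves are. Hence the residues vanish by a degree count, and we can apply Kawakami's Bogomolov--Sommese theorem \cite{Kaw} for surfaces without boundary. This gives unobstructedness in mixed characteristic (Theorem \ref{th:unobstructed}).

Several ingredients are borrowed. Covering constructions in deformation theory go back to Hacking \cite{Hac}, and Bogomolov--Sommese vanishing was used to kill obstructions on surfaces by Hacking and Prokhorov \cite{HP} and by Kawakami. The filtration of $\cO_Y$ along $S$ is the one with which Hacon and Witaszek \cite{HW} and Arvidsson, Bernasconi and Lacini \cite{ABL} proved that $X$ is Cohen--Macaulay.

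Klt threefold singularities which are not Cohen--Macaulay are known for $p=2,3,5$ \cite{CT,Ber,ABL}. We show that suitable cones of this kind do not lift to $W_2$. The question therefore has a complete answer.

\medskip\noindent
\textbf{Theorem \ref{th:iff}.} \emph{The following are equivalent: {\rm(1)} $p>5$; {\rm(2)} every three-dimensional klt singularity over $k$ lifts to $W$; {\rm(3)} every three-dimensional klt singularity over $k$ lifts to $W_2$.}
\medskip

In section 2 we study graded algebras attached to $\Q$-divisors on a surface. In section 3 we prove the vanishing theorem, and in section 4 we deduce unobstructedness. In section 5 we describe a plt blow-up as a graded deformation, and in section 6 we prove the main theorem. Section 7 gives an obstruction to lifting modulo $p^2$, which is applied to examples in section 8.

\section{Graded algebras on a surface}

Let $S$ be a normal projective surface over $k$ and $\Lambda$ a free abelian group of finite rank $\ell$. Let $\lambda\mapsto D_\lambda$ be a homomorphism from $\Lambda$ to the group of $\Q$-Cartier $\Q$-divisors on $S$. We put
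\[
\cB=\bigoplus_{\lambda\in\Lambda}\cO_S(\fl{D_\lambda})\chi^\lambda\subset k(S)[\Lambda],\qquad V=\Spec_S\cB,\qquad \Omega=\Omega_{\cB/k}.
\]
The sheaf $\Omega$ of K\"ahler differentials is a graded $\cB$-module. We write $\chi_1,\dots,\chi_\ell$ for the monomials of a basis of $\Lambda$. Shifts are defined by $\cF(\lambda)_\mu=\cF_{\lambda+\mu}$, and $\Ext^i$ is taken in the category of sheaves of graded $\cB$-modules, with maps of degree zero.

For a prime divisor $P$ on $S$, let $m_P$ be the order of the subgroup of $\Q/\Z$ formed by the coefficients of $P$ in the $D_\lambda$. Set
\[
B=\sum_P\Big(1-\frac1{m_P}\Big)P .
\]
Thus $B$ is the smallest divisor such that $\{D_\lambda\}\le B$ for all $\lambda$. We shall use the condition
\begin{equation}\tag{K}
D_\kappa=\dv(\theta)+B\quad\text{for some $\kappa\in\Lambda$ and some rational $2$-form $\theta\neq0$ on $S$.}
\end{equation}

Choose $N>0$ such that all $D_{N\lambda}$ are Cartier. Locally on $S$, the algebra $\cB$ has homogeneous units in all degrees of $N\Lambda$. Hence $V$ is a variety of dimension $\ell+2$. It is normal, since $\cB$ is cut out of $k(S)[\Lambda]$ by valuations. For a coherent graded $\cB$-module $\cF$, the sheaves $\cF_\lambda$ are coherent on $S$ and
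\begin{equation}\label{eq:periodic}
\cF_{\lambda+N\mu}\cong\cF_\lambda\otimes\cO_S(D_{N\mu}).
\end{equation}
Let $y\in S$ be a closed point. The $N$-th power of a homogeneous non-unit of the stalk $\cB_y$ lies in $\mathfrak m_y\cB_y$. These non-units generate the unique maximal homogeneous ideal, and the quotient is a Laurent polynomial ring in $\ell$ variables. It follows that the fibre of $V$ over $y$ is, as a set, one orbit of the torus $T=\Spec k[\Lambda]$, of codimension two. By the graded Nakayama lemma, a finitely generated graded projective $\cB_y$-module is a sum of shifts of $\cB_y$.

The next two lemmas are multigraded forms of computations of Watanabe for $\Z$-graded rings (see \cite{Wat}).

\begin{lemma}\label{lem:volume}
If {\rm(K)} holds, then the canonical class of $V$ is trivial.
\end{lemma}

\begin{proof}
After removing finitely many points of $S$, we have local \'etale coordinates $t,u$ such that $D_\lambda=d_\lambda\dv(t)$ for all $\lambda$. Then
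\[
\cB=\cO_S\otimes_{k[t]}k[M],\qquad M=\{(a,\lambda)\in\Z\times\Lambda\mid a+d_\lambda\ge0\}.
\]
Let $m$ be the common denominator of the $d_\lambda$. We have $k[M]=k[z,w_1^{\pm1},\dots,w_\ell^{\pm1}]$ for suitable monomials $z,w_i$, and $t^a\chi^\lambda$ has order $m(a+d_\lambda)$ along $z=0$. Put $\eta=\dlog\chi_1\wedge\dots\wedge\dlog\chi_\ell$. The form
\[
dt\wedge du\wedge\eta=\pm\, t\,\dlog z\wedge du\wedge\dlog w_1\wedge\dots\wedge\dlog w_\ell
\]
vanishes to order $m-1$ along $z=0$ and nowhere else. By (K), $\theta\wedge\eta$ has order $md_\kappa$ along $z=0$. Thus $\chi^{-\kappa}\theta\wedge\eta$ has neither zeros nor poles in codimension one.
\end{proof}

\begin{lemma}\label{lem:lci}
Suppose that $p>5$, that {\rm(K)} holds, and that $(S,B)$ is klt. Then $V$ is a local complete intersection.
\end{lemma}

\begin{proof}
A klt surface pair with coefficients of the form $1-1/m$ is strongly $F$-regular when $p>5$ (\cite{Har}, \cite[Theorem 3.1]{HX}). We work over an affine open set $\Spec A\subset S$. Take $0\ne c\in A$ such that $A_c$ is regular and all $D_\lambda$ are zero on $\Spec A_c$. There are a power $q$ of $p$ and a $q^{-1}$-linear map
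\[
\phi:A(\lceil(q-1)B\rceil)\longrightarrow A,\qquad\phi(c)=1.
\]
Extend $\phi$ to $k(S)$. Define $\Phi(f\chi^{q\lambda})=\phi(f)\chi^\lambda$, and let $\Phi$ be zero in degrees outside $q\Lambda$. Since the coefficients of $B$ are less than one,
\[
\fl{qD_\lambda}\le q\fl{D_\lambda}+\fl{qB}\le q\fl{D_\lambda}+\lceil(q-1)B\rceil .
\]
Hence $\Phi$ is a $q^{-1}$-linear map $\cB\to\cB$ with $\Phi(c)=1$. As $\cB_c$ is regular, $V$ is strongly $F$-regular \cite[Theorem 3.3]{HH1}. In particular $V$ is Cohen--Macaulay, and so it is Gorenstein by Lemma \ref{lem:volume}.

Let $(O,\mathfrak n)$ be the local ring of $V$ at the generic point of the fibre over a closed point of $S$. It has dimension two and infinite residue field. Let $J$ be a parameter ideal which is a reduction of $\mathfrak n$. All ideals of $O$ are tightly closed, so the Brian\c con--Skoda theorem \cite[Theorem 5.4]{HH2} gives $\mathfrak n^2\subset\overline{J^2}\subset J$. The Gorenstein ring $O/J$ therefore has length at most two. Thus $O$ has embedding dimension at most three and is a hypersurface. The local complete intersection locus is open and $T(k)$-invariant, so it contains the whole fibre.
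\end{proof}

If $V$ is a local complete intersection, then $\Omega$ is its cotangent complex and locally has projective dimension at most one. It is free in codimension one and has positive depth at all other points. Hence $\Omega$ is torsion free.

\begin{proposition}\label{prop:duality}
Suppose that {\rm(K)} holds and that $V$ is a local complete intersection. If $H^0(S,\Omega_{\kappa+\lambda})=0$, then $\Ext^2(\Omega,\cB(-\lambda))=0$.
\end{proposition}

\begin{proof}
Put $K_S=\dv(\theta)$. Since $0\le\{D_\mu\}\le B$, we have
\[
\fl{D_{\kappa-\mu}}=K_S-\fl{D_\mu}\qquad(\mu\in\Lambda).
\]
In particular $\cB_\kappa=\omega_S$. For a locally free graded $\cB$-module $\cP$ of finite rank, restriction to degree zero gives a map
\[
\mathcal Hom_{\cB}(\cP,\cB(\kappa))_0\longrightarrow\mathcal Hom_{\cO_S}(\cP_0,\omega_S).
\]
It is an isomorphism for $\cP=\cB(\mu)$ by the preceding formula, and hence for every $\cP$. The sheaf $\cP_0$ is reflexive, so it is Cohen--Macaulay. Serre duality \cite[Theorem 5.71]{KM} now gives functorial isomorphisms
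\[
\Ext^i(\cP,\cB(\kappa))\cong H^{2-i}(S,\cP_0)^* .
\]

Let $\cF=\Omega(\kappa+\lambda)$. Take a surjection onto $\cF$ from a finite sum $\cP$ of shifts of $\cB$ tensored with line bundles on $S$. Its kernel $\cP'$ is locally free. We obtain the exact sequence
\[
H^1(\cP_0)^*\to H^1(\cP'_0)^*\to\Ext^2(\cF,\cB(\kappa))\to H^0(\cP_0)^*\to H^0(\cP'_0)^* .
\]
Because $H^0(\cF_0)=0$, the first map is surjective and the last is injective. Thus the middle group, which is $\Ext^2(\Omega,\cB(-\lambda))$, vanishes.
\end{proof}

\section{Vanishing theorem for K\"ahler differentials}

We say that $S$ is \emph{of del Pezzo type} if there is a klt pair $(S,\Gamma)$ with $-(K_S+\Gamma)$ ample. We use the following case of a theorem of Kawakami.

\begin{theorem}[{\cite[Theorem 1.2]{Kaw}}]\label{th:BS}
Let $S'$ be a projective klt surface over $k$ with $\kappa(S',K_{S'})=-\infty$, and let $p>5$. If $G'$ is a Weil divisor with $-G'$ big, then
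\[
H^0\big(S',(\Omega^1_{S'}\otimes\cO_{S'}(G'))^{**}\big)=0 .
\]
\end{theorem}

In the next theorem there is no assumption on the singularities of the supports of the $D_\lambda$.

\begin{theorem}\label{th:vanishing}
Suppose that $p>5$, that $S$ is of del Pezzo type, and that $V$ is a local complete intersection. If $-D_\mu$ is big, then $H^0(S,\Omega_\mu)=0$.
\end{theorem}

\begin{proof}
Let $\alpha\in H^0(S,\Omega_\mu)$. At the generic point of $S$ we write
\[
\alpha=\chi^\mu\Big(\beta+\sum_{i=1}^\ell g_i\dlog\chi_i\Big),
\]
with a rational $1$-form $\beta$ and rational functions $g_i$ on $S$. Since $\Omega$ is torsion free, it suffices to show that $\beta$ and the $g_i$ vanish.

Locally on $S$, the section $\alpha$ is a finite sum of terms $a\,db$, where $a=f\chi^{\mu-\lambda}$ and $b=h\chi^\lambda$ are nonzero homogeneous sections of $\cB$. We have
\begin{equation}\label{eq:adb}
a\,db=\chi^\mu fh\Big(\dlog h+\sum_i\lambda_i\dlog\chi_i\Big),\qquad\dv(fh)+D_\mu\ge0 .
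\end{equation}
Hence $g_i\in H^0(S,\cO_S(\fl{D_\mu}))=0$.

Let $\pi:\wt S\to S$ be the minimal resolution and put $G=\fl{\pi^*D_\mu}$. Then $-G$ is big. By \eqref{eq:adb}, near every point of $\wt S$ the form $\beta$ is a sum of terms $fh\dlog h$, in which $fh$ is a regular section of $\cO_{\wt S}(G)$. Let $C\subset\wt S$ be an integral curve. As a rational section of $\Omega^1_{\wt S}(G)$, the form $\beta$ has at most a logarithmic pole at the generic point of $C$. Its residue is locally equal to $\sum\ord_C(h)\,(fh)|_C$. So the residue is a regular section of $\cO_{\wt S}(G)|_C$ on the whole of $C$, and it vanishes if $G\cdot C<0$. Therefore
\begin{equation}\label{eq:poles}
\text{$\beta$, as a section of $\Omega^1_{\wt S}(G)$, has poles only along curves $C$ with $G\cdot C\ge0$.}
\end{equation}

We now contract these curves. Adding to $\Gamma$ a small multiple of a general very ample curve $H$, we get a klt pair on $S$ with $\Q$-linearly trivial log canonical divisor. Its crepant pull-back is a klt pair $(\wt S,\wt\Gamma)$, and $\wt\Gamma\ge0$ because $\pi$ is minimal. Let $-G=P+Z$ be the Zariski decomposition, with $P$ nef and big. By the base point free theorem for klt surfaces \cite[\S4]{Tan}, $P$ defines a birational contraction $\sigma:\wt S\to S'$. The pair $(S',\sigma_*\wt\Gamma)$ is klt, so $S'$ is $\Q$-factorial and klt. Moreover $-K_{S'}\sim_\Q\sigma_*\wt\Gamma$, and this divisor is nonzero as it contains the image of $H$. Thus $\kappa(S',K_{S'})=-\infty$.

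Suppose $G\cdot C\ge0$. If $C$ is a component of $Z$, then $P\cdot C=0$. Otherwise $0\le P\cdot C\le-Z\cdot C\le0$. In both cases $\sigma$ contracts $C$. By \eqref{eq:poles}, $\beta$ is a global section of $(\Omega^1_{S'}\otimes\cO_{S'}(\sigma_*G))^{**}$. Since $-\sigma_*G$ is big, Theorem \ref{th:BS} gives $\beta=0$.
\end{proof}

\section{Unobstructed graded deformations}

Fix $0\ne e\in\Lambda$, and grade the polynomial ring $W[s]$ by $\deg s=e$. By a \emph{base} we mean a quotient $A$ of $W[s]$ by a homogeneous $(p,s)$-primary ideal. The main examples are
\[
A_{m,n}=W_m[s]/(s^n)\qquad(m,n\ge1).
\]
A \emph{graded deformation of $\cB$ over $A$} is a sheaf $\cA$ of $\Lambda$-graded flat $A$-algebras on $S$, together with an isomorphism $\cA\otimes_Ak\cong\cB$. Equivalently, it is a $T$-equivariant deformation of $V$ over $\Spec A$.

\begin{theorem}\label{th:unobstructed}
Suppose that $p>5$ and that {\rm(K)} holds. Suppose also that there is an effective $\Q$-divisor $\Delta_S$ such that $(S,B+\Delta_S)$ is klt and $-(K_S+B+\Delta_S)$ is ample, and that $-D_e$ is nef. Then for every surjection $A'\to A$ of bases, every graded deformation of $\cB$ over $A$ extends to $A'$.
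\end{theorem}

\begin{proof}
We may assume that the kernel of $A'\to A$ has length one. It then lies in degree $je$ for some $j\ge0$. By Lemma \ref{lem:lci}, the cotangent complex of $\cB$ is $\Omega$. By the theory of the cotangent complex, the extension exists if and only if a class in
\[
\Ext^2(\Omega,\cB(-je))
\]
vanishes. For this see \cite[III.2.1, IV.2.4]{Ill}, or apply \cite[Theorem 1.4]{Ols} to the quotient stacks by $T$. Now
\[
-D_{\kappa+je}=-(K_S+B+\Delta_S)+\Delta_S-jD_e
\]
is the sum of an ample, an effective and a nef divisor, so it is big. Theorem \ref{th:vanishing} gives $H^0(S,\Omega_{\kappa+je})=0$. Hence the obstruction group is zero by Proposition \ref{prop:duality}.
\end{proof}

\begin{corollary}\label{cor:system}
Under the same assumptions, let $(\cA_{1,n})_{n\ge1}$ be a compatible system of graded deformations of $\cB$ over the rings $k[s]/(s^n)$. It extends to a compatible system $(\cA_{m,n})_{m,n\ge1}$ of graded deformations over the rings $A_{m,n}$.
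\end{corollary}

\begin{proof}
Suppose that $\cA_{m,n}$ has been constructed for a given $m$ and all $n$. First extend $\cA_{m,1}$ to $\cA_{m+1,1}$. Given $\cA_{m+1,n}$, the fibre product $\cA_{m+1,n}\times_{\cA_{m,n}}\cA_{m,n+1}$ is a graded deformation over
\[
A_{m+1,n}\times_{A_{m,n}}A_{m,n+1}=A_{m+1,n+1}/(p^ms^n),
\]
and it restricts to both factors \cite[Lemma 3.4]{Sch}. By Theorem \ref{th:unobstructed} it extends to a deformation $\cA_{m+1,n+1}$.
\end{proof}

\section{Plt blow-ups in terms of graded deformations}

In this section and the next, $p>5$, $(X,\Delta)$ is a three-dimensional klt pair, and $x\in X$ is a closed point. A small $\Q$-factorialization of $X$ contracts only finitely many curves. So after shrinking $X$ we may assume that $X\setminus\{x\}$ is $\Q$-factorial.

\begin{theorem}[{\cite[Proposition 2.15]{GNT}, \cite[Propositions 2.7, 2.11]{HW}}]\label{th:plt}
There are a projective birational morphism $f:Y\to X$, which is an isomorphism over $X\setminus\{x\}$, and an effective $\Q$-divisor $\Delta_Y$ such that:
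\begin{enumerate}
\item[\rm(1)] $S=f^{-1}(x)_{\rm red}$ is a normal prime divisor and $-S$ is $f$-nef;
\item[\rm(2)] $(Y,S+\Delta_Y)$ is $\Q$-factorial and plt, and $-(K_Y+S+\Delta_Y)$ is $f$-ample;
\item[\rm(3)] $\cO_Y(L)$ is Cohen--Macaulay along $S$ for every Weil divisor $L$.
\end{enumerate}
\end{theorem}

Choose a rational function $g$ with a simple zero along $S$, and a rational $3$-form $\psi$ with a simple pole along $S$. On $\Lambda=\Z e\oplus\Z\kappa$ define a homomorphism $\lambda\mapsto L_\lambda$ by
\[
L_e=S-\dv(g),\qquad L_\kappa=\dv(\psi)+S .
\]
No $L_\lambda$ has $S$ as a component. We put $D_\lambda=L_\lambda|_S$ and define $\cB$ and $B$ as in section 2. We also put
\[
\cA=\bigoplus_{\lambda\in\Lambda}\cO_Y(L_\lambda)\chi^\lambda,\qquad s=g\chi^e\in H^0(Y,\cA_e).
\]
Then $(s^n\cA)_\lambda=\cO_Y(L_\lambda-nS)\chi^\lambda$.

\begin{proposition}\label{prop:restriction}
Restriction of rational functions to $S$ gives an isomorphism $\cA/s\cA\cong\cB$. The assumptions of Theorem \ref{th:unobstructed} hold with $\Delta_S=\Delta_Y|_S$.
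\end{proposition}

\begin{proof}
We follow the argument of \cite[Proposition 3.1]{HW}, keeping track of the actual divisors. Let $\Diff$ be the different of $(Y,S)$. Its coefficients lie in $[0,1)$. If $\theta$ is the residue of $\psi$ along $S$, then by definition
\begin{equation}\label{eq:diff}
D_\kappa=\dv(\theta)+\Diff .
\end{equation}

Restriction gives an injection
\begin{equation}\label{eq:res}
\cO_Y(L_\lambda)/\cO_Y(L_\lambda-S)\longrightarrow\cO_S(\fl{D_\lambda}).
\end{equation}
By Theorem \ref{th:plt}(3) the source is a reflexive sheaf on $S$. So surjectivity can be checked after localizing $Y$ at the generic point of a curve in $S$. Let $\pi:\overline Y\to Y$ be a log resolution of this two-dimensional local pair. The strict transform $\overline S$ is isomorphic to the localization of $S$. Write
\[
K_{\overline Y}+\overline S+\Theta=\pi^*(K_Y+S),\qquad F=\lceil\pi^*L_\lambda-\Theta\rceil .
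\]
Then $\Theta|_{\overline S}=\Diff$. The divisor $F-\overline S$ is numerically equivalent over $Y$ to $K_{\overline Y}$ plus an exceptional divisor with coefficients in $[0,1)$. Relative vanishing for surfaces \cite[Theorem 10.4]{Kol} gives $R^1\pi_*\cO_{\overline Y}(F-\overline S)=0$. Since $\pi_*\cO_{\overline Y}(F)\subset\cO_Y(L_\lambda)$, the image of \eqref{eq:res} contains $\cO_S(F|_{\overline S})$. Hence
\[
\fl{D_\lambda}\ge F|_{\overline S}\ge D_\lambda-\Diff .
\]
The coefficient of $\Diff$ is less than one, so $F|_{\overline S}=\fl{D_\lambda}$ and \eqref{eq:res} is surjective.

The same inequality gives $\{D_\lambda\}\le\Diff$ for all $\lambda$, with equality for $\lambda=\kappa$ by \eqref{eq:diff}. Thus $B=\Diff$ and (K) holds. By adjunction $(S,B+\Delta_S)$ is klt and $-(K_S+B+\Delta_S)$ is ample. Finally $-D_e\sim_\Q-S|_S$ is nef.
\end{proof}

Since $s$ is not a zero divisor, the sheaves $\cA_{1,n}=\cA/s^n\cA$ are flat over $k[s]/(s^n)$. They form a compatible system of graded deformations of $\cB$.

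\section{Liftings of klt threefold singularities}

We need two results of Arvidsson, Bernasconi and Lacini \cite{ABL}, both for $p>5$. First, klt threefolds are Cohen--Macaulay. Second, Kawamata--Viehweg vanishing holds on a surface $S$ of del Pezzo type: if $(S,\Gamma)$ is klt and $D$ is a Weil divisor with $D-(K_S+\Gamma)$ nef and big, then $H^i(S,\cO_S(D))=0$ for $i>0$.

\begin{theorem}\label{th:main}
Let $p>5$. Every three-dimensional klt singularity $R=\widehat\cO_{X,x}$ has a lifting $\wt R$ to $W$. If $rK_X$ is Cartier at $x$ for some $r>0$, then $\wt R$ can be chosen so that $rK_{\wt R}$ is Cartier.
\end{theorem}

\begin{proof}
We keep the notation of section 5. By Corollary \ref{cor:system}, the system $\cA_{1,n}=\cA/s^n\cA$ extends to a system $\cA_{m,n}$. We blow this lifting down, as in \cite{CvS}.

Let $\lambda\in\Lambda$ be such that $D_\lambda$ is nef. For $j\ge0$ the divisor $D=D_{\lambda-je}$ is nef. Put $\Gamma=B-\{D\}+\Delta_S$. Then $\Gamma\ge0$, the pair $(S,\Gamma)$ is klt, and
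\[
\fl D-(K_S+\Gamma)=D-(K_S+B+\Delta_S)
\]
is ample. Hence $H^1(S,\cB_{\lambda-je})=0$. By flatness, $(\cA_{m,n})_\lambda$ has a finite filtration whose quotients are among these $\cB_{\lambda-je}$. Therefore its $H^1$ vanishes, and
\[
M_{\lambda}^{m,n}=H^0(S,(\cA_{m,n})_\lambda)
\]
has finite length over $W$. Flatness also gives exact sequences
\[
0\to M_\lambda^{m-1,n}\xrightarrow{\ p\ }M_\lambda^{m,n}\to M_\lambda^{1,n}\to0 .
\]
Put $M_\lambda=\varprojlim_{m,n}M_\lambda^{m,n}$. Inverse limits of modules of finite length are exact. Thus $p$ is not a zero divisor on $M_\lambda$, and
\begin{equation}\label{eq:formal}
M_\lambda/pM_\lambda=\varprojlim_nH^0\big(\cO_Y(L_\lambda)/\cO_Y(L_\lambda-nS)\big)=f_*\cO_Y(L_\lambda)\otimes_{\cO_X}R .
\end{equation}
The last equality is the theorem on formal functions. It applies because a multiple of $S$ is Cartier and has support $f^{-1}(x)$.

Let $\wt R=M_0$. This is a flat $W$-algebra with $\wt R/p=R$. Lift generators of the maximal ideal of $R$ to $\wt R$. The lifts are nilpotent in each $M_0^{m,n}$, so they define a homomorphism $W[[x_1,\dots,x_d]]\to\wt R$. It is surjective modulo $p$, its source is $p$-adically complete, and $\bigcap_ip^i\wt R=0$. Hence it is surjective, and $\wt R$ is a complete Noetherian local ring. This proves the first assertion. In the same way each $M_\lambda$ is a finite $\wt R$-module. Since $R$ is normal and Cohen--Macaulay, so is $\wt R$.

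Now suppose that $rK_X$ is Cartier, and write $f^*K_X=K_Y+cS$. Then $rc\in\Z$. Put
\[
\lambda=\kappa+(\fl c-1)e,\qquad\nu=r\lambda+r\{c\}e .
\]
We have $L_\lambda\sim\fl{f^*K_X}$ and $L_\nu\sim f^*(rK_X)$. So $D_\lambda\equiv-\{c\}D_e$ and $D_\nu\equiv0$ are nef. By \eqref{eq:formal}, $M_\lambda/p\cong\omega_R$ and $M_\nu/p\cong R$. Hence $M_\nu\cong\wt R$. Moreover $M_\lambda$ is the canonical module of $\wt R$, because its Bass numbers are those of $\omega_R$ shifted by one. The product in $\cA_{m,n}$, followed by multiplication by $s^{r\{c\}}$, gives a map
\[
M_\lambda^{\otimes r}\longrightarrow M_\nu\cong\wt R .
\]
Modulo $p$ it is an isomorphism on the regular locus of the punctured spectrum of $R$. So the support of its cokernel meets $\{p=0\}$ in dimension at most one, and has codimension at least two in $\Spec\wt R$. It follows that the $r$-th reflexive power of $\omega_{\wt R}$ is free.
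\end{proof}

\section{Obstructions to liftings modulo $p^2$}

In this section $p$ is arbitrary, and we return to the notation of section 2. The following proposition adapts the argument of Deligne, Illusie and Raynaud \cite{DI} to our singular graded setting.

\begin{proposition}\label{prop:kodaira}
Suppose that $V$ is a local complete intersection and that $\cB$ has a graded deformation $\wt\cB$ over $W_2$. If $-D_\mu$ is ample, then $H^1(S,\cB_\mu)=0$.
\end{proposition}

\begin{proof}
Put $h(\mu)=h^1(S,\cB_\mu)+h^0(S,\Omega_\mu)$. The sheaves $\cB_\lambda$ have depth two and the sheaves $\Omega_\lambda$ are torsion free. By \eqref{eq:periodic}, $h(n\mu)=0$ for $n\gg0$ when $-D_\mu$ is ample. So it suffices to prove $h(\mu)\le h(p\mu)$ for every $\mu$.

The addition and multiplication of Witt vectors of length two make
\[
\cW=\bigoplus_\lambda\,(\cB_\lambda\times\cB_{p\lambda})
\]
a sheaf of graded $W_2$-algebras. It is a square-zero extension of $\cB$ by the module $\cN$ with $\cN_\lambda=\cB_{p\lambda}$, on which $\cB$ acts through Frobenius. The kernel of $\cW\times_\cB\wt\cB\to\cB$ is $\cN\oplus\cB$, and the multiples of $p$ form the submodule $\{(a^p,a)\}$. Hence
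\[
\cC=(\cW\times_\cB\wt\cB)/p
\]
is a graded $k$-algebra which is a square-zero extension of $\cB$ by $\cN$. Let $\cQ=\Omega_{\cC/k}\otimes_\cC\cB$. The conormal sequence
\[
0\to\cN\to\cQ\to\Omega\to0
\]
is exact on the left, because $\cN$ is torsion free and $V$ is generically smooth.

The formula $(a,b)\mapsto a^{p-1}da+db$ on $\cW$ defines a $k$-derivation from $\cC$ to $\bigoplus_\lambda\Omega_{p\lambda}$, where again $\cB$ acts through Frobenius. It induces a map $\zeta:\cQ_\mu\to\Omega_{p\mu}$ whose restriction to $\cN_\mu=\cB_{p\mu}$ is $d$. Thus we have a map of complexes in degrees $0,1$,
\[
[\cN_\mu\to\cQ_\mu]\longrightarrow C^\bullet:=[\cB_{p\mu}\xrightarrow{d}\Omega_{p\mu}],
\]
and hence a map $H^0(\Omega_\mu)\to\mathbb H^1(C^\bullet)$. The induced map $\Omega_\mu\to\mathcal H^1(C^\bullet)$ is the inverse Cartier operator. It is injective at the generic point, and therefore injective everywhere. Frobenius identifies $\cB_\mu$ with $\mathcal H^0(C^\bullet)$. So in the exact sequence
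\[
0\to H^1(S,\cB_\mu)\to\mathbb H^1(C^\bullet)\to H^0(S,\mathcal H^1(C^\bullet))
\]
the image of the last map contains a copy of $H^0(\Omega_\mu)$. All maps are linear up to a Frobenius twist, and $k$ is perfect. We conclude that $h(\mu)\le\dim\mathbb H^1(C^\bullet)\le h(p\mu)$.
\end{proof}

\begin{lemma}\label{lem:graded}
Let $\Lambda=\Z$ and $D_n=nL$, with $L$ an ample Weil divisor. Let $\widehat R$ be the completion at the vertex of $R=\bigoplus_{n\ge0}H^0(S,\cO_S(nL))$. If $\widehat R$ lifts to $W_2$, then $\cB$ has a graded deformation over $W_2$.
\end{lemma}

\begin{proof}
Write $R=k[x_1,\dots,x_d]/(f_i)$ with homogeneous $f_i$. Let $\sum_i\rho_{li}f_i=0$ be homogeneous generators of the relations. Choose homogeneous lifts $\wt f_i,\wt\rho_{li}$ over $W_2$, and write $\sum_i\wt\rho_{li}\wt f_i=ph_l$. Lift the $x_j$ to a given lifting of $\widehat R$. There $\wt f_i$ takes a value $pg_i$ with $g_i\in\widehat R$, and flatness gives
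\[
\sum_i\rho_{li}g_i=h_l\quad\text{in }\widehat R .
\]
These equations still hold if we replace $g_i$ by its component of degree $\deg f_i$. Represent this component by a homogeneous polynomial. Then every relation among the $f_i$ lifts to a relation among the $\wt f_i-pg_i$. Hence $W_2[x_1,\dots,x_d]/(\wt f_i-pg_i)$ is a flat graded lifting of $R$. Its localizations at homogeneous elements of positive degree give a graded deformation of $\cB$ on $S=\operatorname{Proj}R$.
\end{proof}

\section{Applications}

\subsection{Strongly $F$-regular threefold singularities}

\begin{corollary}
Let $X$ be a strongly $F$-regular threefold over $k$, and let $p>5$. The complete local ring of $X$ at any closed point lifts to $W$.
\end{corollary}

\begin{proof}
Locally there is an effective $\Q$-divisor $\Delta$ such that $K_X+\Delta$ is $\Q$-Cartier and $(X,\Delta)$ is strongly $F$-regular \cite[Theorem 4.3]{SS}. Such a pair is klt \cite[Theorem 3.3]{HaW}, so Theorem \ref{th:main} applies.
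\end{proof}

\subsection{Non-liftable cones over log del Pezzo surfaces}

A surface singularity whose minimal resolution has a chain of smooth rational curves as exceptional locus is toric, in every characteristic \cite[\S3]{LN}. We call it a \emph{$(-n)$-point} if the chain is a single curve of self-intersection $-n$.

\begin{proposition}\label{prop:cone}
Let $S$ be a normal projective rational surface of Picard number one with $-K_S$ ample. Let $E\subset S$ be an integral curve whose strict transform on the minimal resolution is a smooth rational curve. Assume:
\begin{enumerate}
\item[\rm(1)] the singular points on $E$ are $(-n)$-points, and the strict transform of $E$ meets each of their exceptional curves transversally once;
\item[\rm(2)] the other singular points are of type $A_n$;
\item[\rm(3)] there is a numerically trivial Weil divisor $\tau\not\sim0$ which is Cartier near $E$.
\end{enumerate}
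Put $L=E+\tau$. Then $X=\Spec\bigoplus_{n\ge0}H^0(S,\cO_S(nL))$ is a klt threefold, and its complete local ring at the vertex does not lift to $W_2$.
\end{proposition}

\begin{proof}
The divisor $L$ is ample and $-K_S\sim_\Q cL$ with $c>0$. Let $Y=\Spec_S\bigoplus_{n\ge0}\cO_S(nL)$. The morphism $f:Y\to X$ contracts the zero section $S_\infty$. Formally locally $S$ is toric and $L$ is linearly equivalent to a toric divisor. So $Y$ is formally a simplicial toric variety with $S_\infty$ an invariant prime divisor, and $(Y,S_\infty)$ is plt. Computing over the smooth locus of $S$, we find $K_Y+S_\infty\sim_\Q cS_\infty$. Thus $K_X$ is $\Q$-Cartier and $K_Y+(1-c)S_\infty=f^*K_X$. Hence $X$ is klt.

Let $\Lambda=\Z$ and $D_n=nL$. Over a singular point $\mathbb A^2/\mu_n$ of $S$, the variety $V$ is formally the toric variety $(\mathbb A^2\times\mathbb G_m)/\mu_n$, where $\mu_n$ acts on $\mathbb G_m$ by the character corresponding to $L$. This is the product of $\mathbb G_m$ and $\mathbb A^2/\mu_d$, where $\mu_d$ is the kernel of the character. At points of $E$ the class of $L$ generates the local class group, by (1) and (3), so $d=1$. At the other singular points $\mathbb A^2/\mu_d$ is smooth or of type $A_{d-1}$. Thus $V$ is a local complete intersection.

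By (1) the curve $E$ is smooth, so $E\cong\PP^1$ and $\cO_S(-\tau)|_E\cong\cO_E$. We have the exact sequence
\[
0\to\cO_S(-L)\to\cO_S(-\tau)\to\cO_E\to0 .
\]
By (3), $H^0(S,\cO_S(-\tau))=0$. Hence $H^1(S,\cO_S(-L))\ne0$. The result follows from Proposition \ref{prop:kodaira} and Lemma \ref{lem:graded}.
\end{proof}

\subsection{An example in characteristic two}

We use the surface of Keel and McKernan \cite{KeM}; see also \cite{CT}. Let $p=2$. Blow up the seven points $q$ of $\PP^2(\mathbb F_2)$, with exceptional curves $E_q$. The seven $\mathbb F_2$-rational lines become disjoint $(-2)$-curves. Contracting them, we obtain a surface $S$ of Picard number one with seven $A_1$ points.

Fix one point $q_0$ and let $E$ be the image of $E_{q_0}$. Since $K_S\cdot E=-1$, the divisor $-K_S$ is ample. Let $H$ be the class of a line and let $\tau$ be the image of
\[
\wt\tau=2H-\sum_{q\ne q_0}E_q .
\]
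The divisor $2\wt\tau$ is linearly equivalent to the sum of the strict transforms of the four lines not containing $q_0$. So $2\tau\sim0$. On those four curves $\wt\tau$ has degree $-1$, so $\tau$ is not Cartier, and in particular $\tau\not\sim0$. On the other three lines it has degree $0$, so $\tau$ is Cartier near $E$. Thus Proposition \ref{prop:cone} applies.

\subsection{Examples in characteristics three and five}

For $p=5$ the following is the surface used in \cite{ABL}, and for $p=3$ we imitate its construction. In $\PP(1,1,2,3)$, with coordinates $a,b,x,y$, consider the sextic surface $S_0$ given by
\begin{align*}
y^2+axy+b^3y&=x^3&&(p=3),\\
y^2+(b-a)xy-ab^2y&=x^3-abx^2&&(p=5).
\end{align*}
The anticanonical pencil is given by $(a:b)$. Its discriminant is $a^3b^9$ for $p=3$ and $a^5b^5(a-3b)^2$ for $p=5$. Let $C$ be the member $a=0$ for $p=3$, and the member $a=3b$ for $p=5$. In the chart $b=1$ it is the cuspidal cubic
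\[
(y-1)^2=(x+1)^3\quad(p=3),\qquad (y-x+1)^2=(x+1)^3\quad(p=5).
\]
At the cusp, the derivative of the equation of $S_0$ with respect to $a$ is $-1$ for $p=3$ and $1$ for $p=5$. So $S_0$ is smooth along $C$. The other singular members are nodal. Hence $S_0$ is a del Pezzo surface of degree one, with one $A_8$ point for $p=3$ and two $A_4$ points for $p=5$. In both cases it has Picard number one.

The curve $P=\{x=y=0\}$ satisfies $-K_{S_0}\cdot P=1$ and is not a member of the anticanonical pencil. So $\tau_0=P+K_{S_0}$ is numerically trivial and $\tau_0\not\sim0$.

Blow up three times over the cusp, so that the total transform of $C$ has normal crossings. The last exceptional curve is a $(-1)$-curve. It meets transversally three disjoint smooth rational curves: the first two exceptional curves, with self-intersections $-3$ and $-2$, and the strict transform of $C$, with self-intersection $1-4-1-1=-5$. Contract these three curves. We obtain a surface $S$ of Picard number one. The image $E$ of the $(-1)$-curve satisfies
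\[
K_S\cdot E=-1+\frac13+0+\frac35=-\frac1{15},
\]
so $-K_S$ is ample. The pull-back of $\tau_0$ is numerically trivial, and it is Cartier near the total transform of $C$. The new singular points are rational, so it descends to a divisor $\tau\not\sim0$ on $S$ which is Cartier near $E$. Thus Proposition \ref{prop:cone} applies again.

\begin{theorem}\label{th:iff}
The following are equivalent:
\begin{enumerate}
\item[\rm(1)] $p>5$;
\item[\rm(2)] every three-dimensional klt singularity over $k$ lifts to $W$;
\item[\rm(3)] every three-dimensional klt singularity over $k$ lifts to $W_2$.
\end{enumerate}
\end{theorem}

\begin{proof}
Theorem \ref{th:main} shows that (1) implies (2), and (2) clearly implies (3). The three cones constructed above show that (3) fails for $p=2,3,5$.
\end{proof}

\begin{thebibliography}{BBKW}
\bibitem[AZ]{AZ} P.~Achinger and M.~Zdanowicz, \emph{Serre--Tate theory for Calabi--Yau varieties}, J. Reine Angew. Math. 780 (2021).
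\bibitem[ABL]{ABL} E.~Arvidsson, F.~Bernasconi and J.~Lacini, \emph{On the Kawamata--Viehweg vanishing theorem for log del Pezzo surfaces in positive characteristic}, Compos. Math. 158 (2022), arXiv:2006.03571.
\bibitem[Ber]{Ber} F.~Bernasconi, \emph{Kawamata--Viehweg vanishing fails for log del Pezzo surfaces in characteristic 3}, J. Pure Appl. Algebra 225 (2021).
\bibitem[BBKW]{BBKW} F.~Bernasconi, I.~Brivio, T.~Kawakami and J.~Witaszek, \emph{Lifting globally $F$-split surfaces to characteristic zero}, J. Reine Angew. Math. (2024), arXiv:2205.01779.
\bibitem[CT]{CT} P.~Cascini and H.~Tanaka, \emph{Purely log terminal threefolds with non-normal centres in characteristic two}, Amer. J. Math. 141 (2019), arXiv:1607.08590.
\bibitem[CvS]{CvS} S.~Cynk and D.~van Straten, \emph{Small resolutions and non-liftable Calabi--Yau threefolds}, Manuscripta Math. 130 (2009).
\bibitem[DI]{DI} P.~Deligne and L.~Illusie, \emph{Rel\`evements modulo $p^2$ et d\'ecomposition du complexe de de Rham}, Invent. Math. 89 (1987).
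\bibitem[GNT]{GNT} Y.~Gongyo, Y.~Nakamura and H.~Tanaka, \emph{Rational points on log Fano threefolds over a finite field}, J. Eur. Math. Soc. 21 (2019).
\bibitem[Hac]{Hac} P.~Hacking, \emph{Compact moduli of plane curves}, Duke Math. J. 124 (2004).
\bibitem[HP]{HP} P.~Hacking and Y.~Prokhorov, \emph{Smoothable del Pezzo surfaces with quotient singularities}, Compos. Math. 146 (2010).
\bibitem[HW]{HW} C.~Hacon and J.~Witaszek, \emph{On the rationality of Kawamata log terminal singularities in positive characteristic}, Algebr. Geom. 6 (2019); numbering as in arXiv:1706.03204.
\bibitem[HX]{HX} C.~Hacon and C.~Xu, \emph{On the three dimensional minimal model program in positive characteristic}, J. Amer. Math. Soc. 28 (2015).
\bibitem[Har]{Har} N.~Hara, \emph{Classification of two-dimensional $F$-regular and $F$-pure singularities}, Adv. Math. 133 (1998).
\bibitem[HaW]{HaW} N.~Hara and K.-i.~Watanabe, \emph{$F$-regular and $F$-pure rings vs.\ log terminal and log canonical singularities}, J. Algebraic Geom. 11 (2002).
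\bibitem[HH1]{HH1} M.~Hochster and C.~Huneke, \emph{Tight closure and strong $F$-regularity}, M\'em. Soc. Math. France 38 (1989).
\bibitem[HH2]{HH2} M.~Hochster and C.~Huneke, \emph{Tight closure, invariant theory, and the Brian\c con--Skoda theorem}, J. Amer. Math. Soc. 3 (1990).
\bibitem[Ill]{Ill} L.~Illusie, \emph{Complexe cotangent et d\'eformations I}, Lecture Notes in Math. 239, Springer, 1971.
\bibitem[Kaw]{Kaw} T.~Kawakami, \emph{Bogomolov--Sommese vanishing and liftability for surface pairs in positive characteristic}, Adv. Math. 409 (2022), arXiv:2108.03768.
\bibitem[QF1]{QF1} T.~Kawakami, T.~Takamatsu, H.~Tanaka, J.~Witaszek, F.~Yobuko and S.~Yoshikawa, \emph{Quasi-$F$-splittings in birational geometry}, Ann. Sci. \'Ec. Norm. Sup\'er. (2025).
\bibitem[QF2]{QF2} T.~Kawakami, T.~Takamatsu, H.~Tanaka, J.~Witaszek, F.~Yobuko and S.~Yoshikawa, \emph{Quasi-$F$-splittings in birational geometry II}, Proc. Lond. Math. Soc. 128 (2024).
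\bibitem[KeM]{KeM} S.~Keel and J.~McKernan, \emph{Rational curves on quasi-projective surfaces}, Mem. Amer. Math. Soc. 140 (1999).
\bibitem[Kol]{Kol} J.~Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Univ. Press, 2013.
\bibitem[KM]{KM} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.
\bibitem[LN]{LN} Y.~Lee and N.~Nakayama, \emph{Simply connected surfaces of general type in positive characteristic via deformation theory}, Proc. Lond. Math. Soc. 106 (2013).
\bibitem[Ols]{Ols} M.~Olsson, \emph{Deformation theory of representable morphisms of algebraic stacks}, Math. Z. 253 (2006).
\bibitem[Sch]{Sch} M.~Schlessinger, \emph{Functors of Artin rings}, Trans. Amer. Math. Soc. 130 (1968).
\bibitem[SS]{SS} K.~Schwede and K.~E.~Smith, \emph{Globally $F$-regular and log Fano varieties}, Adv. Math. 224 (2010).
\bibitem[Tan]{Tan} H.~Tanaka, \emph{Minimal model program for excellent surfaces}, Ann. Inst. Fourier 68 (2018).
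\bibitem[Wat]{Wat} K.-i.~Watanabe, \emph{$F$-regular and $F$-pure normal graded rings}, J. Pure Appl. Algebra 71 (1991).
\bibitem[Zda]{Zda} M.~Zdanowicz, \emph{Liftability of singularities and their Frobenius morphism modulo $p^2$}, Int. Math. Res. Not. (2018).
\end{thebibliography}
\end{document}
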